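\documentclass[english]{amsart}
\usepackage{amsmath,amssymb}
\newtheorem{stm}{}[section]
\newenvironment{theorem}{\begin{stm}{\bf Theorem.}}{\end{stm}}
\newenvironment{proposition}{\begin{stm}{\bf Proposition.}}{\end{stm}}
\newenvironment{lemma}{\begin{stm}{\bf Lemma.}}{\end{stm}}
\newenvironment{corollary}{\begin{stm}{\bf Corollary.}}{\end{stm}}
\newenvironment{conjecture}{\begin{stm}{\bf Conjecture.}}{\end{stm}}
\newenvironment{definition}{\begin{stm}{\bf Definition.}}{\end{stm}}
\newenvironment{remark}{\begin{stm}{\bf Remark.}\rm}{\end{stm}}
\numberwithin{equation}{section}
\newcommand\C{{\mathbb C}}
\newcommand\R{{\mathbb R}}
\newcommand\D{{\mathbb D}}
\newcommand\bP{{\mathbb P}}
\newcommand\sA{{\mathcal A}}
\newcommand\sF{{\mathcal F}}
\newcommand\sH{{\mathcal H}}
\newcommand\sQ{{\mathcal Q}}
\newcommand\sT{{\mathcal T}}
\newcommand\sV{{\mathcal V}}
\newcommand\sW{{\mathcal W}}
\newcommand\hX{{\widehat X}}
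\DeclareMathOperator{\re}{Re}
\DeclareMathOperator{\im}{Im}
\DeclareMathOperator{\Levi}{Levi}

\title{DENSE ENTIRE CURVES ON CALABI-YAU MANIFOLDS}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

{\bf Abstract:} We show that every complex projective manifold $X$ with $c_1(X)=0$ contains an entire curve which is dense for the classical topology. More precisely, holomorphic maps $\C\to X$ satisfy the approximation theorem of Runge, with interpolation of jets on any closed discrete set. This establishes, for these manifolds, Campana's conjecture on the entire curves of `special' manifolds. No standard conjecture is assumed.

The proof enlarges a given disc of $X$ by a definite factor, by solving an extremal problem. Two estimates control the extremal disc. The first one, in \S 3, comes from the holonomy of the Ricci-flat metric. The second one, in \S 4, comes from B\'ezout's theorem, and bounds the unstability of the tangent bundle along discs with a general jet.

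We apply the result in \S 7 to manifolds with nef anticanonical bundle, and to Iitaka fibrations.

\tableofcontents

\section{\bf Introduction.}

Let $X$ be a connected complex projective manifold. It is `special' if no rank-one subsheaf of any $\Omega^p_X$, $p>0$, has Kodaira dimension $p$. In \cite[\S 5]{Ca10}, special manifolds are (conditionally) decomposed into towers of fibrations whose orbifold fibres have either $\kappa_+=-\infty$ or $\kappa=0$. This decomposition leads to an extension of Lang's conjectures, which includes the following statement. An entire curve $\C\to X$ is said to be `dense' if its image is dense for the classical topology.

\begin{conjecture}\label{conj} (Campana; see \cite[\S 9]{Ca04} and \cite{CW}) If $X$ is special, it contains a dense entire curve, and any two of its points lie on an entire curve.
\end{conjecture}

The two basic cases are the rationally connected manifolds, and the manifolds with $c_1=0$. The first one is settled in \cite{CW}, and Runge approximation for it is proved in \cite{DGX1}.

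In the second case, the results known to us use additional geometry, such as fibrations by tori. They concern elliptic and Kummer K3 surfaces (\cite{BL}, \cite{AF}), further K3 surfaces and Wehler manifolds (\cite{XZ}), and torus fibrations (\cite{A2}). For many hyperk\"ahler manifolds the Kobayashi pseudodistance is known to vanish (\cite{KLV}, \cite{KL}), which is a weaker property. For an arbitrary manifold with $c_1=0$, the existence of one nonconstant entire curve is very recent (\cite{OAI}; see also \cite{Iw}, \cite{LSWZ}). That curve is produced by Brody's lemma, which does not locate it: it could be a rigid rational curve.

\begin{definition} A complex manifold $X$ has the `Runge property' if the following holds. Let $K\subset\C$ be compact with connected complement, let $\Sigma\subset\C$ be closed and discrete, and let $f$ be a holomorphic map from a neighbourhood of $K\cup\Sigma$ to $X$. Then $f$ is a uniform limit on $K$ of entire curves which agree with $f$, to any prescribed finite orders, at the points of $\Sigma$.
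\end{definition}

\begin{theorem}\label{main} A connected complex projective manifold with $c_1(X)=0$ in $H^2(X,\R)$ has the Runge property.
\end{theorem}

Taking $\Sigma=\mathbb Z$, we get:

\begin{corollary} For such a manifold, every countable subset lies on a dense entire curve, and every finite jet of curve is the jet of a dense entire curve. In particular, conjecture \ref{conj} holds for $X$.
\end{corollary}

Say that $X$ is `irreducible' if it is simply connected of dimension $n\geq 2$, with $c_1=0$, and if its Ricci-flat K\"ahler metrics have holonomy $SU(n)$ or $Sp(n/2)$. Write $\D_r=\{|z|<r\}$. For a polynomial $Z$, the notation $g\equiv f \bmod Z$ means that $g$ and $f$ agree at each root of $Z$, to the order of that root. The core of theorem \ref{main} is:

\begin{theorem}\label{ext} Let $X$ be projective and irreducible, and let $0<\rho<1$. There is $R_1>1$, depending only on $X$ and $\rho$, with the following property. Let $f_0$ be a holomorphic map from a neighbourhood of $\overline\D_1$ to $X$, and let $Z$ be a polynomial whose roots lie in $\overline\D_\rho-\{0\}$. Then $f_0$ is a uniform limit on $\overline\D_\rho$ of holomorphic maps $\D_{R_1}\to X$ which are $\equiv f_0\bmod Z$.
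\end{theorem}

{\bf Outline of the proof:} Fix an $N$-jet close to that of $f_0$, with $N$ large. Among the discs with this jet, we minimise a weighted area, with a reward for the radius, and a penalty which keeps the first $M_0N^2$ Taylor coefficients close to those of $f_0$. If the jet is general, and as long as the area is at most $N^2$, the penalty blocks only $O(N)$ deformations of the disc (\S 4). The disc is stable under the other ones. Since $X$ is not flat, this bounds its speed near the boundary by $O(N)$ (\S 3). The area thus grows with the radius at the rate $O(N^2)$, and the radius gains a definite amount before the area reaches $N^2$ (\S 5).

\begin{remark} The use of extremal discs, and of their second variation along a frame unitary on the boundary, is the method of \cite{OAI}. Discs are deformed and enlarged in turn in \cite{DGX2}, on Fano manifolds. Lemma \ref{sard} is an explicit form of Yomdin's quantitative Sard theorem \cite{Yo}, and the finite-dimensional model of \S 4 follows the idea of the formal arc theorem of Grinberg-Kazhdan and Drinfeld \cite{Dr}. The new ingredients are propositions \ref{speed} and \ref{generic}, and the extremal problem which combines them.
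\end{remark}

Until the end of the proof of theorem \ref{ext}, $X$ is irreducible of dimension $n$. The letters $C,c$ denote positive constants which depend only on $X$ and $\rho$, and may change from line to line. We write $dA$ for Lebesgue measure, and $\|h\|_r$ for the quadratic mean of $|h|$ on the circle $|z|=r$.

\section{\bf Discs and their unitary frames.}

Embed $X$ in $\bP^\ell$, with affine cone $\hX\subset\C^{\ell+1}$. Let $\omega$ be the Ricci-flat metric in the hyperplane class (\cite{Ya}). Its pull-back to $\hX-\{0\}$ is the Levi form of a smooth function $\varphi$ such that $\varphi(tx)=\varphi(x)+\log|t|^2$. We normalise by $f^*\omega=\pi^{-1}|f'|^2dA$. Let $\Omega$ be a holomorphic $n$-form of pointwise norm $1$.

Let $P_\alpha$ be homogeneous equations of the scheme $X$, of the same degree $\geq2$. Let $J$ be a minor of size $\ell-n$ of their Jacobian matrix, not identically zero on $\hX$. Cramer's rule gives polynomial maps $w_\alpha$, and vector fields $\xi_0,\dots,\xi_\ell$ tangent to $\hX$, homogeneous of degree $\deg J\geq 1$, such that:
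\begin{equation}\label{cramer}
\sum_i v_i\,\xi_i(x)=J(x)\,v-\sum_\alpha \big(dP_\alpha(x)v\big)\,w_\alpha(x),\qquad v\in\C^{\ell+1}.
\end{equation}
As $J$ varies, these `basic' fields span the tangent bundle of $\hX-\{0\}$.

\

$\bullet$ A `disc' is a holomorphic map $f:\D_R\to X$ with $\int(R-|z|)f^*\omega<\infty$. Its Green potential is
$$T(z)=\int\log\Big|\frac{R^2-\bar wz}{R(z-w)}\Big|^2f^*\omega(w)\geq 0.$$
The mean of $T$ on $|z|=r$ is $2\int\log\big(R/\max(r,|w|)\big)f^*\omega$, and tends to $0$ as $r\to R$. If $F:\D_R\to\hX-\{0\}$ is a holomorphic lift of $f$, then $\varphi(F)+T$ is harmonic. We may thus choose $F$ with $\varphi(F)=-T$. This `normalised' lift is bounded, and its radial limits satisfy $\varphi(F)=0$ almost everywhere.

$\bullet$ Let $h_i(z)$ be small polynomials, indexed by the basic fields. Moving $F(z)$ by the time-one flow of $\sum h_i(z)\xi_i$ gives a lift $F^h$ of a new disc $f^h$. Since the $\xi_i$ vanish at $0$, the function $\varphi(F^h)-\varphi(F)$ and its derivatives with respect to $h$ are bounded on $\D_R$.

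$\bullet$ The $\xi_i(F)$ induce bounded sections of $f^*T_X$, which we call the basic sections. Let $\sV$ be the $\C[z]$-module they generate. Let $\sH$ be its completion for the norm $\|s\|$ given by the quadratic mean of the radial limits.

\

For a frame $S=(s_1,\dots,s_n)$, we put $|S|^2=\sum|s_i|^2$, and $Su=\sum u_is_i$.

\begin{lemma}\label{frame} The elements of $\sH$ are holomorphic sections of $f^*T_X$, and convergence in $\sH$ implies locally uniform convergence. There is a holomorphic frame $S$ of $f^*T_X$ such that $u\mapsto Su$ is an isometry of the Hardy space $H^2(\D_R,\C^n)$ onto $\sH$. Moreover, $|\Omega(S)|=1$ and $|S|\leq Ce^{CT}$.
\end{lemma}

{\bf Proof:} By homogeneity and compactness, $|s|\leq Ce^{CT}\max_\sigma|\Omega(s,\sigma)|$ at each point, where $\sigma$ runs through the $(n-1)$-tuples of basic sections. The maps $s\mapsto\Omega(s,\sigma)$ extend continuously from $\sV$ to maps $\sH\to H^2$, and they determine the boundary values of $s$. This gives the first assertion.

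Multiplication by $z/R$ is an isometry of $\sH$, and $\bigcap_j z^j\sH=0$. We argue as in \cite{Ha}. Let $(s_i)$ be an orthonormal basis of $\sH\ominus z\sH$. The $(z/R)^js_i$ form an orthonormal basis of $\sH$. By taking Fourier coefficients, we see that the $s_i$ are orthonormal at almost every boundary point, so there are at most $n$ of them. They span every fibre, because $\sV$ does. They thus form a frame. The functions $\Omega(s_i,\sigma)$ have bounded boundary values, whence $|S|\leq Ce^{CT}$.

An $n$-tuple $\sigma$ of basic sections is of the form $SB$, with $B$ a bounded holomorphic matrix. We have $\Omega(\sigma)=\Omega(S)\det B$, and $|\Omega(\sigma)|=|\det B|$ on the boundary. Also $\max_\sigma|\Omega(\sigma)|\geq ce^{-CT}$. The harmonic function $\log|\Omega(S)|$ thus has radial limits $0$ almost everywhere, and modulus at most $C+CT$. Since the means of $T$ tend to $0$, it is bounded, and so vanishes. $\square$

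\

Fix an integer $k\geq1$. We shall use the coordinate $\zeta$ defined by $z=Re^{\zeta/k}$, so that $\partial_\zeta f=zf'/k$. Put:
$$d\nu=\frac{1}{\pi k}e^{2\re\zeta}dA(\zeta),\qquad \sA(R,f)=\int_{\D_R}\big(1-|z/R|^{2k}\big)f^*\omega,\qquad E=\int|zf'|^2d\nu.$$
Thus $\nu$ is the radial probability measure with $\nu(\D_r)=(r/R)^{2k}$. The left derivative of $\sA$ with respect to $\log R$ is $2E\leq+\infty$. For any bounded lift $G:\D_R\to\hX$ of $f$, not identically zero, Jensen's formula gives:
\begin{equation}\label{jensen}
\sA(R,f)\leq k\Big(\lim_{r\to R}\int_0^{2\pi}\varphi(G(re^{it}))\frac{dt}{2\pi}-\int\varphi(G)\,d\nu\Big),
\end{equation}
with equality if $G$ has no zero.

\begin{lemma}\label{var} Let $f_t=f^{h(t)}$, with $h(t)$ of bounded degree, holomorphic in $t$, and $h(0)=0$. Let $s\in\sV$ be the derivative of $f_t$ at $t=0$. Then, at $t=0$:
$$\partial_t\partial_{\bar t}\,\sA=k\|s\|^2-k\int|s|^2d\nu,\qquad\text{and, if } E<\infty:\quad\partial_t\sA=\int\langle s,zf'\rangle\,d\nu.$$
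\end{lemma}

{\bf Proof:} For $G=F^{h(t)}$, the limit in (\ref{jensen}) is the mean of the boundary values, and we may differentiate under the integrals. This gives the first formula. For the second one, take $R=1$, and let $\mu(r)$ be the mean of $\partial_t\varphi(F^{h(t)})$ on $|z|=r$. Then $r\mu'(r)$ is twice the mean of $\langle s,zf'\rangle$, and $\partial_t\sA=k\int_0^1r^{2k}\mu'(r)dr$. $\square$

\section{\bf Stable discs have bounded speed.}

A frame with $|\Omega(S)|=1$ satisfies $|S|^2\geq n$, with equality only where it is unitary. Along a fast curve, the curvature makes this inequality strict in the mean, except in certain flat directions. We first construct a weight which takes care of these.

Compactify $T_X$ as $\overline T=T_X\cup\bP(T_X)$. The Levi-Civita connection defines a horizontal distribution on $\overline T$, tangent to $\bP(T_X)$. Let $\Delta_h\psi$ be the trace of the Levi form of a function $\psi$ on this distribution. Let $\Phi\subset\bP(T_X)$ be the set of lines whose holomorphic sectional curvature is zero.

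\begin{lemma}\label{psi} There is a smooth function $\psi\geq0$ on $\overline T$ such that $\Delta_h\psi>2$ on $\Phi$.
\end{lemma}

{\bf Proof:} It suffices to find $\psi$ on $\bP(T_X)$ with $\Delta_h\psi>0$ on $\Phi$. If there is none, the Hahn-Banach theorem gives a probability measure $\mu$ on $\Phi$ with $\Delta_h^*\mu=0$. Locally, $\Delta_h^*$ is the sum of the squares of a real horizontal frame, plus terms of lower order.

The metric is real-analytic, and its holonomy is transitive on the tangent lines. Any two points of $\bP(T_X)$ are thus joined by a horizontal path. By Nagano's theorem \cite{Na}, the horizontal fields and their iterated brackets span every tangent space. So $\Delta_h^*$ is hypoelliptic (\cite{Ho}), and $\mu$ is smooth. But $\Phi$ is a proper real-analytic subset, since $X$ is not flat. This is a contradiction. $\square$

\

Write the tangent vectors to $T_X$ at $v$ as pairs $(s,w)$, with $s$ horizontal and $w$ vertical. For $\epsilon>0$, put:
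$$\Psi(v)=\epsilon\log(1+|v|^2)+\epsilon^{3/2}\psi(v),\qquad |(s,w)|_\Psi^2=|s|^2+\Levi\Psi(s,w).$$
A holomorphic section $s$ along a curve $g(\zeta)$ defines the tangent vector $\tilde s=(s,\nabla_\zeta s)$ at the point $v=\partial_\zeta g$.

\begin{lemma}\label{gain} One can fix $\epsilon,\epsilon_1,c_0>0$ such that:

1. $\frac12|s|^2\leq|(s,w)|^2_\Psi\leq C(|s|^2+|w|^2)$, $\ 0\leq\Psi\leq C(1+|v|)$, and $|\partial\Psi(s,w)|\leq C(1+|v|)\,|(s,w)|_\Psi$.

2. Let $g$ be a holomorphic map to $X$ from a square of side $1/\lambda\leq\epsilon_1$. Let $S$ be a holomorphic frame along $g$ with $|\Omega(S)|=1$, and write $\partial_\zeta g=S\alpha$. If $\big||\alpha|/\lambda-1\big|\leq\epsilon_1$, then the mean of $\Theta:=\sum_i|\tilde s_i|^2_\Psi$ on the square is at least $n+c_0$.
\end{lemma}

{\bf Proof:} The Levi form of $\log(1+|v|^2)$ is $|w|_{FS}^2-\mathrm{Rm}(s,\bar s,v,\bar v)/(1+|v|^2)$, where $|w|_{FS}$ is the Fubini-Study norm, and $\mathrm{Rm}$ is the curvature. The second term has trace zero in $s$, since $\omega$ is Ricci-flat. We also have:
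$$\Levi\psi(s,w)\geq\Levi\psi(s,0)-C|s||w|_{FS}-C|w|^2_{FS}.$$
For $\epsilon$ small, it follows that $|(s,w)|^2_\Psi\geq|s|^2+\langle Bs,s\rangle+\frac\epsilon2|w|^2_{FS}$, where $B$ is Hermitian, $|B|\leq C\epsilon$, and $\mathrm{tr}\,B\geq\epsilon^{3/2}\Delta_h\psi(v)-C\epsilon^2$. Since $|w|/(1+|v|^2)\leq|w|_{FS}\leq|w|$, this gives 1 for any small fixed $\epsilon$. By the inequality of arithmetic and geometric means:
\begin{equation}\label{amgm}
\Theta\geq\tfrac12|S|^2+\tfrac n2\det(1+2B)^{1/n}\geq n+\tfrac12(|S|^2-n)+\epsilon^{3/2}\Delta_h\psi(\partial_\zeta g)-C\epsilon^2,
\end{equation}
with $C$ independent of $\epsilon$.

We claim that, for $\epsilon_1$ small, and in the situation of 2, either the mean of $|S|^2-n$ is at least $\epsilon_1$, or the mean of $\Delta_h\psi(\partial_\zeta g)$ is at least $1$. This claim does not involve $\epsilon$. By (\ref{amgm}), it implies 2 for $\epsilon$ small.

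Take counterexamples with $\epsilon_1\to0$, and rescale them to the unit square. Since $\det S^*S=1$, we have $S^*S\to1$ in $L^1$, and so $|g'|^2\to1$ in $L^1$. The area thus does not concentrate. By the mean value inequality \cite[Lemma 4.3.1]{MS}, a subsequence of the maps converges locally uniformly. So do the frames, which are bounded in $L^2$. The limit curve has $|g'|=1$, and carries a holomorphic unitary frame. Hence $g^*T_X$ is flat, and the tangent lines of $g$ lie in $\Phi$. Since $\lambda\to\infty$, lemma \ref{psi} gives $\Delta_h\psi(\lambda g')\geq2$ eventually, on each compact subset of the open square. As $\Delta_h\psi$ is bounded, this is a contradiction. $\square$

\

Fix a smooth nonzero function $\chi=\chi(\re\zeta)$, with $0\leq\chi\leq1$, supported in $-2\leq\re\zeta\leq-1$. For a disc $f$ and $s\in\sH$, put:
$$\sQ(s)=\int\big(\chi|\tilde s|_\Psi^2+(1-\chi)|s|^2\big)d\nu\ \geq\ \frac12\int|s|^2d\nu .$$
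Write $zf'=Sa$, with $S$ as in lemma \ref{frame}, and put $r_*=Re^{-1/k}$.

\begin{proposition}\label{speed} There are a number $\eta>0$, inverse of an integer, and constants $C(\delta)$ for $\delta>0$, all depending only on $X$, with the following property. Let $k\geq\eta^{-2}$ be a multiple of $1/\eta$. Let $f$ be a disc, and $b$ a finite Blaschke product of $\D_R$, such that:
\begin{equation}\label{stable}
|\partial_\zeta b|\leq2\eta|b|\ \text{ for }\re\zeta\geq-1/\eta,\qquad \sQ(bs)\leq(1+\eta)\|s\|^2\ \text{ for all }s\in\sH.
\end{equation}
Then $\|a\|^2_{r_*}\leq\delta E+C(\delta)k^2$ for every $\delta>0$.
\end{proposition}

{\bf Proof:} Here the constants $C$ do not depend on $\eta\leq1/8$. We use the test function $u=\frac1{\eta k}\sum_{0\leq j<\eta k}(z/R)^j$. It satisfies $\|u\|_R^2=1/(\eta k)$ and $\|\partial_\zeta u\|_R\leq\eta\|u\|_R$. For $-3\leq\re\zeta\leq0$ and $|\im\zeta|\leq\pi k$, we have:
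\begin{equation}\label{bump}
|u-1|\leq\eta|\zeta|,\qquad|u|\leq\min\big(1,C/(\eta|\zeta|)\big).
\end{equation}
For a holomorphic function $h$, one has $\widetilde{hs}=h\tilde s+(0,(\partial_\zeta h)s)$. Applying (\ref{stable}) to $us_i$ and to $(\partial_\zeta u)s_i$, we get $\int\chi|\partial_\zeta(ub)|^2|S|^2d\nu\leq C\eta^2\|u\|_R^2$. Summing (\ref{stable}) over the sections $us_i$ then gives:
\begin{equation}\label{upper}
\eta k\int|ub|^2\big(\chi\Theta+(1-\chi)|S|^2\big)d\nu\leq n+C\eta .
\end{equation}
On a circle with $\re\zeta\geq-1/\eta$, the mean of $\eta k|ub|^2$ is at least $e^{6\eta\re\zeta}$. Put $c_1=\int\chi\,d\nu$, which does not depend on $k$. Using (\ref{bump}) for the second inequality, we obtain:
\begin{equation}\label{lower}
\eta k\int(1-\chi)|ub|^2d\nu\geq1-c_1-C\eta,\qquad\eta k\int_{|\im\zeta|\leq\eta^{-2}}\chi|ub|^2d\nu\geq c_1-C\eta .
\end{equation}

Fix $\eta$, and assume that the conclusion fails for some $\delta$. There is then a sequence of examples with $\|a\|_{r_*}^2\geq\delta E+\gamma k^2$ and $\gamma\to\infty$. Put $\alpha=a/k$, so that $\partial_\zeta f=S\alpha$. Let $\Pi$ be the rectangle $-3<\re\zeta<0$, $|\im\zeta|<\eta^{-2}+1$. We write $C'$ for constants depending also on $\eta$ and $\delta$.

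The mean of $\int_\Pi|\partial_\zeta f|^2dA(\zeta)$ over the rotations of the disc is at most $C'E/k^2$, and the mean of $|\alpha|^2$ at $\zeta=-1$ is $\|a\|_{r_*}^2/k^2$. After a rotation, the value $\lambda$ of $|\alpha|$ at $\zeta=-1$ thus satisfies:
$$\lambda^2\geq\gamma,\qquad\int_\Pi|\partial_\zeta f|^2dA\leq C'\lambda^2.$$
By (\ref{stable}) and (\ref{bump}), applied to rotations of $u$, we also have $\int_\Pi|S|^2dA\leq C'$. Now $|\alpha|\leq|S|^{n-1}|\partial_\zeta f|$, because $|\Omega(S)|=1$. By H\"older's inequality, $\int_\Pi|\alpha/\lambda|^{2/n}dA\leq C'$. A subsequence of the holomorphic maps $\alpha/\lambda$ thus converges locally uniformly on $\Pi$, to a limit which is not identically zero. We may assume that $ub$ converges too.

Remove small neighbourhoods of the zeros of this limit, and cut the rest of $\Pi$ into small squares on which $|\alpha|/\lambda$ and $\chi|ub|^2e^{2\re\zeta}$ are almost constant. Since $\lambda\to\infty$, lemma \ref{gain}(2) applies to a suitable subdivision of each of them. With (\ref{lower}), and since $\Theta\geq0$ and $|S|^2\geq n$, the lower limit of the left side of (\ref{upper}) is thus at least $n+c_0c_1-C\eta$. This is impossible if $\eta$ has been chosen small enough. $\square$

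\section{\bf Discs with a general jet.}

Let $f_0$ and $Z$ be as in theorem \ref{ext}. Fix radii, depending only on $X$ and $\rho$:
$$\rho<\rho_1<\theta<r_1<r_2<r_3<r_4<1,\qquad\text{with } r_2^8\geq\theta^\eta.$$
Let $N$ be an integer, large in terms of $f_0$ and $Z$. The symbols $O(1)$, $o(1)$ refer to $N\to\infty$, and may depend on $f_0$ and $Z$.

Put $M=M_0N^2$. The constants in the expressions $e^{CN^2}$ and $e^{-cM}$ below do not depend on the integer $M_0\geq4$. We choose $M_0$, in terms of $X$ and $\rho$, so large that the finitely many quantities $e^{CN^2-cM}$ met in \S 4 and \S 6 tend to $0$.

\

$\bullet$ Choose a linear form $L(x)=\sum l_i(z)x_i$ with polynomial coefficients, and a holomorphic lift $x_0$ of $f_0$ near $\overline\D_1$, such that $L(x_0)=1$. (Approximate by polynomials a B\'ezout identity for some lift, and rescale this lift.) Fix a minor $J$ with $J(x_0(0))\neq0$.

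$\bullet$ The set $\{(z,x):x\in\hX,\ L(x)\neq0\}$ is a closed submanifold of a Stein open set. By \cite{DG}, it is a holomorphic retract of a neighbourhood. Let $\varrho(z,x)\in\hX-\{0\}$ be the second component of the retraction.

$\bullet$ Let $f$ be a disc with $f(0)=f_0(0)$. Let $s$ be a section of $f^*T_X$, represented by a vector $\hat s$ tangent to $\hX$ along $F$. We define germs at $0$ by:
$$x_f=\frac F{L(F)},\qquad y_f=\frac{x_f-x_0}Z,\qquad\dot y(s)=\frac{\hat s-L(\hat s)x_f}{L(F)Z}.$$
Thus $\dot y(s)$ is the variation of $y_f$ along $s$. Write $y^{<m}$ for the Taylor polynomial of degree $<m$ of a germ $y$. When $m$ is given, put $[s]=\|\dot y(s)^{<m}\|_\theta$, and $[S]^2=\sum[s_i]^2$. For $h$ holomorphic on $\D_\theta$, we have:
\begin{equation}\label{module}
[hs]\leq\sup_{\D_\theta}|h|\cdot[s].
\end{equation}

$\bullet$ Choose $n$ of the coordinates of $\C^{\ell+1}$ which are local coordinates at $x_0(0)$ on $\hX\cap\{L|_{z=0}=1\}$. Let $y_{(i)}\in\C^n$ be the corresponding components of the $i$-th Taylor coefficient of $y$. The $N$-jet of $f$ at $0$ is equivalent to the vector $j(f)=(y_{f,(1)},\dots,y_{f,(N)})\in\C^{nN}$.

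\begin{definition} Let $f:\D_R\to X$ be a disc, with $1<R\leq2$, and let $M/2\leq m\leq M$ be an integer. The pair $(f,m)$ is `admissible' if:
$$f(0)=f_0(0),\qquad\int(1-|z/R|^2)f^*\omega\leq N^2,\qquad\|y_f^{<m}\|_\theta\leq N^{-1/2}.$$
\end{definition}

The means of $T$ on the circles of radius $\geq\rho$ are then at most $CN^2$. Lemma \ref{frame} thus only controls $S$ up to factors $e^{CN^2}$. For a general jet, we shall replace this exponent by $CN$:

\begin{proposition}\label{generic} For $N$ large, there is a map $f_1$ with $f_1(0)=f_0(0)$ and $\|y_{f_1}\|_\theta\leq N^{-2}$, at distance $o(1)$ from $f_0$ on a fixed neighbourhood of $\overline\D_1$, which has the following property. For every admissible $(f,m)$ with $j(f)=j(f_1)$, there is a monic polynomial $q$ of degree at most $CN$, with roots in $\D_{r_1}$, such that:
$$[qS]^2\leq e^{CN}\int_{r_2<|z|<1}|S|^2dA.$$
\end{proposition}

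We need three lemmas. The first one is classical, and follows from Jensen's formula and Harnack's inequality.

\begin{lemma}\label{minmod} Let $r<r'$ and $\lambda\geq1$. Let $h$ be holomorphic on $\D_{r'}$, with $|h|\leq e^\lambda$ and $\sup_{\D_r}|h|\geq e^{-\lambda}$. There is a monic polynomial $q$ of degree at most $C\lambda$, with roots in $\overline\D_{(r+r')/2}$, such that $|h|\geq e^{-C\lambda}|q|$ on $\D_r$. Here $C$ depends only on $r,r'$.
\end{lemma}

\begin{lemma}\label{close} Let $(f,m)$ be admissible, and put $g=\varrho(z,x_0+Zy_f^{<m})$. On $\D_{\rho_1}$, we have:
$$g-x_0=o(1),\qquad g\equiv x_0\bmod Z,\qquad|F-L(F)g|\leq e^{-cM}.$$
Moreover, $|J(F)|\geq e^{-CN^2}$ at some point of $\D_{\rho_1}$.
\end{lemma}

{\bf Proof:} On the disc of radius $(\rho_1+\theta)/2$, we have $y_f^{<m}=o(1)$. This gives the first two assertions. The map $F-L(F)g$ is $O(1)$ on this disc, and vanishes to order $m$ at $0$. Schwarz's lemma gives the third one.

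Fix a circle of radius between $\rho$ and $\rho_1$ on which $J(x_0)$ has no zero. At one of its points, $|F|\geq ce^{-T/2}\geq e^{-CN^2}$. At this point, $F/L(F)=x_0+o(1)$, and we conclude by homogeneity of $J$. $\square$

\begin{lemma}\label{sard} Let $B\subset\R^D$ be defined by polynomial equations of degree at most $d$. Let $p:\R^D\to\R^h$ be the projection to the first $h$ coordinates, and let $e:\R^D\to\R^D$ be linear, with $e(B)\subset[-1,1]^D$. Assume that
$$|pv_1\wedge\dots\wedge pv_h|\leq\delta\,|ev_1\wedge\dots\wedge ev_h|$$
whenever the $v_i$ satisfy the linearised equations at a point of $B$. Then $\mathrm{vol}\,p(B)\leq(8d+4)^D\delta$.
\end{lemma}

{\bf Proof:} Let $P$ be the sum of the squares of the equations, and let $P_t=tP+\sum_{i>h}x_i^{2d+2}$. The equations $\partial P_t/\partial x_i=0$, $i>h$, have leading terms $(2d+2)x_i^{2d+1}$. They thus define a variety $V_t\subset\C^D$, finite over $\C^h$, of pure dimension $h$, and of degree at most $(2d+1)^D$. By compactness of the Chow varieties, the projective closures of the $V_t$ converge along some sequence $t\to+\infty$. Let $V$ be the affine part of the limit.

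If $y\in p(B)$, a point at which $P_t$ is minimal on the real fibre $p^{-1}(y)$ lies in $V_t$. These points remain bounded, and $P$ tends to $0$ along them. Hence $p(B)=p(B\cap V)$.

The real algebraic set $B\cap V$ has dimension at most $h$. Let $e_I$ be any $h$ of the components of $e$. For almost every $y\in\R^h$, the set $V\cap e_I^{-1}(y)$ has at most $(2d+1)^D$ points. The area formula, on the $h$-dimensional strata of $B\cap V$, gives:
$$\mathrm{vol}\,p(B)\leq\int|\mathrm{Jac}\,p|\leq\delta\sum_I\int|\mathrm{Jac}\,e_I|\leq\delta\,2^D\,2^h(2d+1)^D.\qquad\square$$

\

{\bf Proof (of \ref{generic}):} {\it Step 1: an algebraic model.} Fix $m$, and a point $z_1$ of the annulus $r_2<|z|<r_3$. Let $z_1,\dots,z_M$ be the roots of $z^M=z_1^M$. A `model' consists of:

$\bullet$ a monic polynomial $Q$ of degree $2M$;

$\bullet$ a polynomial map $G:\C\to\C^{\ell+1}$ of degree $<4M$, with $\|G\|_1\leq e^{C_0N^2}$, $G(z_j)\neq0$, and $P_\alpha(G)\equiv0\bmod Q^2$;

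$\bullet$ a polynomial map $y$ of degree $<m$, with $y(0)=0$, $\|y\|_\theta\leq1$, and $G\equiv L(G)(x_0+Zy)\bmod z^m$.

The constant $C_0$ is specified in step 3. To a model we attach the vector space $\sT$ of the pairs $(U,u)$ of polynomial maps, of degrees $<5M$ and $<m$, such that $u(0)=0$ and:
\begin{equation}\label{lin}
dP_\alpha(G)U\equiv0\bmod Q,\qquad U\equiv L(U)(x_0+Zy)+L(G)Zu\bmod z^m.
\end{equation}
We give it the Hermitian norm:
$$|(U,u)|^2=e^{-2C_0N^2}\|U\|_1^2+\|u\|_\theta^2+\sum_j\frac{|G(z_j)\wedge U(z_j)|^2}{|G(z_j)|^4}.$$
Let $\kappa>0$. The model is `bad' if there is a linear form $\lambda$ of norm $1$ on $\C^n$ such that:
\begin{equation}\label{bad}
|\lambda(u_{(N)})|\leq e^{-\kappa N}|(U,u)|\quad\text{for all }(U,u)\in\sT\text{ with }u_{(1)}=\dots=u_{(N-1)}=0.
\end{equation}

{\it Step 2: bad models have few jets.} We describe the bad models by equations of bounded degree in at most $CM$ real unknowns. To the coefficients of $Q,G,y$ and $\lambda$, we add those of the quotients $P_\alpha(G)/Q^2$, and also real numbers $t_j$ and unit vectors $v_j$ with $v_j=t_jG(z_j)$. The norm on $\sT$ is then the length of a linear map $\mathcal N(U,u)$, whose last components are the $t_jv_j\wedge U(z_j)$.

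Write the first condition of (\ref{lin}) as $dP_\alpha(G)U=QV_\alpha$. The subspace occurring in (\ref{bad}) is then given by a linear system $\Lambda(U,u,V)=0$ of size at most $CM$. By duality, (\ref{bad}) is equivalent to an identity of linear forms in $(U,u,V)$:
$$\lambda(u_{(N)})=e^{-\kappa N}\langle\mathcal N,\lambda_1\rangle+\langle\Lambda,\lambda_2\rangle,\qquad|\lambda_1|\leq1.$$
We add $\lambda_1,\lambda_2$ to the unknowns, and one slack variable for each of the three inequalities. We get a real algebraic set $B\subset\R^D$, with $D\leq CM$, whose equations have degree bounded in terms of $X$ only.

Let $p=(y_{(1)},\dots,y_{(N)})$. Let $e$ consist of the coefficients of $e^{-C_0N^2}G$ and of $y(\theta z)$, and of the $v_j$. A solution $v$ of the linearised equations gives a pair $(U,u)=(\dot G,\dot y)\in\sT$, with $\deg U<4M$. Its norm is at most $|ev|$, because $v_j\wedge\dot v_j=t_jv_j\wedge U(z_j)$.

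Filter the space of the pairs in $\sT$ with $\deg U<4M$ by the conditions $u_{(1)}=\dots=u_{(i-1)}=0$, for $1\leq i\leq N$. Multiplication by $z^{N-i}$, followed by truncation of $u$, sends such a pair to $\sT$, and does not increase its norm. On the $i$-th term of the filtration, (\ref{bad}) thus gives $|\lambda(u_{(i)})|\leq e^{-\kappa N}|(U,u)|$. We also have $|u_{(i)}|\leq\theta^{-N}|(U,u)|$.

The map $(U,u)\mapsto(u_{(1)},\dots,u_{(N)})$ is block triangular for the orthogonal splitting of this filtration. The product of its $2nN$ real singular values is therefore at most $\delta=(e^{-\kappa N}\theta^{-nN})^{2N}$. By lemma \ref{sard}:
\begin{equation}\label{vol}
\mathrm{vol}\,p(B)\leq\exp\big((CM_0-2\kappa)N^2\big).
\end{equation}

Let now $e_1,\dots,e_n$ be a basis of the tangent space of $\hX\cap\{L|_{z=0}=1\}$ at $x_0(0)$. Consider the maps to $X$ defined by:
$$\varrho\Big(z,\ x_0+Z\sum_{i=1}^n\sum_{l=1}^Nc_{il}z^le_i\Big),\qquad|c_{il}|\leq3^{-N}.$$
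They satisfy the conditions of proximity required of $f_1$. Their jets $j$ depend on the $c_{il}$ in a triangular way, with a fixed invertible diagonal block. These jets thus fill a volume at least $e^{-CN^2}$. Fix $\kappa$ large, in terms of $X$ and $\rho$. By (\ref{vol}) and Fubini's theorem, one of these maps $f_1$ has the following property: for the points $z_1$ in a subset of the annulus of at least half its area, and for all $m$, no bad model has the jet $j(f_1)$.

\

{\it Step 3: from the model to true sections.} Let $(f,m)$ be admissible, with $j(f)=j(f_1)$. By averaging, we can choose $z_1$ in the above subset so that:
\begin{equation}\label{grid}
\sum_j|S(z_j)|^2\leq CM\int_{r_2<|z|<1}|S|^2dA.
\end{equation}
Lemmas \ref{close} and \ref{minmod} give a monic $q_0$, of degree at most $CN^2$, with $|J(F)|\geq e^{-CN^2}|q_0|$ on $\D_{r_4}$. Put $Q=z^{2M-2\deg q_0}q_0^2$. It is divisible by $z^M$, for $M_0$ large. On the unit circle, $e^{-CN^2}\leq|Q|\leq e^{CN^2}$. Since $|J(F)|\leq C|F|$, we have on $\D_{r_4}$:
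\begin{equation}\label{Q}
|Q|\leq e^{CN^2-cM}|J(F)|\,|F|.
\end{equation}
Divide: $F=G+Q^2H$, with $\deg G<4M$. The maps $G/Q^2$ and $H$ are orthogonal on the unit circle. Hence $\|G\|_1$ and $\|H\|_1$ are at most $e^{C_0N^2}$, which defines $C_0$. By (\ref{Q}), $|F-G|\leq e^{CN^2-cM}|F|^2$ on $\D_{r_4}$.

Thus $(Q,G,y_f^{<m})$ is a model, and it is not bad. By duality, there are $(U_i,u_i)\in\sT$ of norm at most $1$, for $i=1,\dots,n$, such that $u_{i,(l)}=0$ for $l<N$, and such that the $e^{\kappa N}u_{i,(N)}$ form the standard basis of $\C^n$. Put:
$$\hat\sigma_i=U_i-\frac1{J(F)}\sum_\alpha\big(dP_\alpha(F)U_i\big)w_\alpha(F).$$
By (\ref{lin}), the quotients $dP_\alpha(F)U_i/Q$ are holomorphic near $\overline\D_1$. Their values on the unit circle bound them by $e^{CN^2}$ on $\D_{r_4}$. By (\ref{Q}), $\hat\sigma_i$ is thus holomorphic on $\D_{r_4}$, with $|\hat\sigma_i-U_i|\leq e^{CN^2-cM}|F|$, and $\hat\sigma_i\equiv U_i\bmod z^M$. By (\ref{cramer}), it is tangent to $\hX$. It therefore defines a section $\sigma_i$ of $f^*T_X$, whose norm is comparable to $|F\wedge\hat\sigma_i|/|F|^2$. By (\ref{lin}), $\dot y(\sigma_i)^{<m}=u_i$. We obtain:
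\begin{equation}\label{sigma}
[\sigma_i]\leq1,\qquad|\sigma_i(z_j)|\leq C,\qquad|\sigma_i|\leq e^{CN^2+CT}\ \text{ on }\D_{r_4}.
\end{equation}

{\it Step 4: comparison with $S$.} Let $\beta=\Omega(\sigma_1,\dots,\sigma_n)$, and let $\beta_{il}$ be obtained from it by replacing $\sigma_i$ by $s_l$. Then $\beta s_l=\sum_i\beta_{il}\sigma_i$.

Let $h=\sum h_iz^i$ be one of these holomorphic functions. By (\ref{sigma}) and lemma \ref{frame}, $\log|h|\leq CN^2+CT$. By subharmonicity, $|h|\leq e^{CN^2}$ on the disc of radius $(r_3+r_4)/2$. For $0\leq i<M$, we have:
$$\frac1M\sum_jh(z_j)z_j^{-i}=\sum_{l\geq0}h_{i+lM}z_1^{lM}.$$
With Cauchy's inequalities, this gives $|h_iz_1^i|\leq\max_j|h(z_j)|+e^{CN^2-cM}$ for every $i\geq0$. Hence, on $\D_{r_1}$:
$$|\beta|\leq C,\qquad|\beta_{il}|\leq C\max_j|S(z_j)|.$$
The coefficient of $z^{nN}$ in $\beta$ is the product of $e^{-n\kappa N}$ by a nonzero number independent of $N$. So $\sup_{\D_\theta}|\beta|\geq e^{-CN}$. Lemma \ref{minmod} gives a monic $q$ of degree at most $CN$, with roots in $\D_{r_1}$, such that $|q/\beta|\leq e^{CN}$ on $\D_\theta$. By (\ref{module}) and (\ref{sigma}), $[qS]\leq e^{CN}\max_j|S(z_j)|$. We conclude by (\ref{grid}). $\square$

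\section{\bf Extremal discs.}

Put $k=k_0N$ and $\Gamma=\gamma k^2$. The constant $k_0$ is a large multiple of $1/\eta$, fixed in lemma \ref{free}. The large constant $\gamma$ is fixed in lemmas \ref{restrict} and \ref{radius}. Both depend only on $X$ and $\rho$, and the constants $C$ of this section depend on neither of them. We then choose $R_1>1$, independently of $N$, $f_0$ and $Z$, such that:
$$R_1\leq\min(2,1/r_2),\qquad\Gamma\log R_1\leq N^2/8.$$

Consider the triples $(R,f,m)$, where $1\leq R\leq R_1$, $M/2\leq m\leq M$, and $f:\D_R\to X$ is a disc with the same $N$-jet at $0$ as the map $f_1$ of proposition \ref{generic}. Put $\sW(R,f)=k\int\chi\,\Psi(\partial_\zeta f)\,d\nu$, and:
$$\sF(R,f,m)=\sA(R,f)-\sW(R,f)+N^3\|y_f^{<m}\|_\theta^2+(M-m)-\Gamma\log R.$$
The integer $m$ is allowed to vary in order to account for bubbling at the origin.

\begin{lemma} The functional $\sF$ attains its minimum, which is negative. At a minimum, $R>1$ and $(f,m)$ is admissible.
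\end{lemma}

{\bf Proof:} The weight defining $\sA$ is bounded below on the support of $\chi$. By lemma \ref{gain}(1), we thus have $0\leq\sW\leq Ck+C\sqrt{k\sA}\leq\sA/2+Ck$. Hence:
$$\sA/2+N^3\|y_f^{<m}\|_\theta^2+(M-m)\leq\sF+\Gamma\log R+Ck.$$
For some $R_0>1$ independent of $N$, we have $\sF(R_0,f_1,M)\leq O(1)-\Gamma\log R_0$. For $N$ large, any triple which does at least as well has $R>1$, $\sA\leq N^2$, $m\geq M-N^2$, and is admissible.

Take a minimising sequence, with $m$ constant. We may assume that the radii converge to $R$, the polynomials $y_f^{<m}$ to $y$, the numbers $\sA$ to $\sA_\infty$, and the normalised lifts, locally uniformly, to $F_\infty$. By (\ref{jensen}) and Fatou's lemma, $-k\int\varphi(F_\infty)d\nu\leq\sA_\infty$. So $F_\infty$ is not identically zero, and defines a holomorphic map $f:\D_R\to X$.

Write $F_\infty=(z/R)^dG$, with $G(0)\neq0$. The maximum principle gives $\varphi(G)\leq0$. Since $-k\int\log|z/R|^2d\nu=1$, (\ref{jensen}) gives $\sA(R,f)+d\leq\sA_\infty$. In particular, $m-d\geq M-2N^2\geq M/2>N$.

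In the limit, we have $G\equiv L(G)(x_0+Zy)\bmod z^{m-d}$. Thus $L(G)$ does not vanish at $0$, and $y_f\equiv y\bmod z^{m-d}$. So $f$ has the prescribed $N$-jet. Finally, $\sW$ passes to the limit, since its integrand converges almost everywhere, and is bounded in $L^2$. The triple $(R,f,m-d)$ is therefore a minimum. $\square$

\

We fix such a minimum $(R,f,m)$.

\begin{lemma}\label{free} For $k_0$ large, there is a finite Blaschke product $b$, divisible by $z^{N+1}$, which satisfies (\ref{stable}). Moreover, $[bS]^2\leq Ce^{-N}$, and $|\partial_\zeta b|\leq2\eta|b|$ for $|z|\geq r_2$.
\end{lemma}

{\bf Proof:} The deformations $f^{th}$ with $h$ divisible by $z^{N+1}$ preserve the $N$-jet. By lemma \ref{var}, the inequality $\partial_t\partial_{\bar t}\sF\geq0$ gives:
\begin{equation}\label{second}
\sQ(s)\leq\|s\|^2+N^3[s]^2
\end{equation}
for $s\in z^{N+1}\sV$. By density and Fatou's lemma, this holds for $s\in z^{N+1}\sH$.

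Let $B$ be the Blaschke product of $\D_R$ having the same roots as the polynomial $q$ of proposition \ref{generic}. Then $|B/q|\leq e^{CN}$ on $\D_\theta$, while $|B|\geq e^{-CN}$ and $|zB'/B|\leq CN$ for $r_2\leq|z|\leq R$. Put $b=(z/R)^{\eta k}B$. For $k_0$ large, it has the required order at $0$, and the required derivative. We have $(r_2/R)^{2k+2\eta k}\geq r_2^{8k}\geq\theta^{\eta k}$. Hence:
$$[bS]^2\leq e^{CN}\theta^{2\eta k}\int_{r_2<|z|<1}|S|^2dA\leq e^{CN}\theta^{\eta k}\int|bS|^2d\nu\leq e^{-N}\int|bS|^2d\nu,$$
for $k_0$ large. By (\ref{second}), $\frac12\int|bS|^2d\nu\leq n+N^3[bS]^2$. Thus $[bS]^2\leq Ce^{-N}$. By (\ref{module}) and lemma \ref{frame}, $[bs]^2\leq Ce^{-N}\|s\|^2$ for every $s\in\sH$. So (\ref{second}) implies (\ref{stable}). $\square$

\begin{lemma}\label{restrict} For $\gamma$ large, $E\leq\Gamma$. Moreover, there is an absolute constant $l_0\geq2$ such that $\int_{\re\zeta<-l_0}|zf'|^2d\nu\leq\Gamma/4$.
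\end{lemma}

{\bf Proof:} We compare $f$ with its restrictions to smaller discs. The derivative of $\sW$ with respect to $\log R$ is finite, and is at most $Ck(k+\sqrt E)$, by lemma \ref{gain}(1). Since $R>1$, the minimality shows that $E$ is finite, and that $2E\leq\Gamma+Ck(k+\sqrt E)$. For $\gamma$ large, this gives $E\leq\Gamma$, and then $\sW\leq Ck\sqrt\gamma\leq\Gamma/k$.

For every $l>0$, we now have:
$$\sA(R,f)-\sA(Re^{-l/k},f)\leq(l+1)\Gamma/k.$$
This follows from the minimality if $Re^{-l/k}\geq1$, and from $\sF\leq0$ otherwise. For $l\geq2$, the area of $f$ on $-l\leq\re\zeta\leq1-l$ is thus at most $2(l+1)\Gamma/k$. Since $|zf'|^2d\nu=ke^{2\re\zeta}f^*\omega$, it remains to sum over the integers $l>l_0$. $\square$

\begin{lemma}\label{radius} For $\gamma$ large, $R=R_1$.
\end{lemma}

{\bf Proof:} Assume that $R<R_1$. Let $s\in\sV$ be such that $\tau:=zf'-s$ is divisible by $z^{N+1}$. The $N$-jet of $f^h$ is a submersive function of $h$. By the implicit function theorem, there is a family $f_t$ as in lemma \ref{var}, with derivative $s$, which has the same $N$-jet as $f(e^tz)$. For $t$ real and small, $(e^tR,f_t(e^{-t}z),m)$ is one of our triples. The terms $\sA$ and $\sW$ are invariant under rescaling. The vanishing of $d\sF/dt$ thus reads:
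\begin{equation}\label{first}
\Gamma=2\re\Big(\int\langle s,zf'\rangle d\nu-k\int\chi\,\partial\Psi(\tilde s)\,d\nu-N^3\big\langle\dot y(\tau)^{<m},y_f^{<m}\big\rangle_\theta\Big).
\end{equation}
By lemma \ref{frame} and (\ref{stable}), the right side is continuous on $\sH$. So (\ref{first}) holds for every $s\in\sH$ with $s\equiv zf'\bmod z^{N+1}$.

Recall that $zf'=Sa$. Write $a/b=g_-+g_+$, where $g_-$ is the sum of the principal parts, and $g_+$ is holomorphic on $\D_R$. These two terms are orthogonal on $|z|=r_*$, so that $\|g_\pm\|_{r_*}\leq2\|a\|_{r_*}$. We choose:
$$s=S\,bg_-,\qquad\tau=S\,bg_+.$$
Then $s\in\sH$, and $\|s\|=\|g_-\|_R\leq2\|a\|_{r_*}$. For $\re\zeta\geq-l_0$, we have $|b|\geq c$ and $|\partial_\zeta b|\leq1$. So (\ref{stable}) gives:
$$\int_{\re\zeta\geq-l_0}\big(|s|^2+\chi|\tilde s|^2_\Psi\big)d\nu\leq C\sQ(bs)\leq C\|a\|^2_{r_*}.$$
On the rest of the disc, we estimate $\tau$. Write $g_+=\sum_{l\geq0}(z/R)^{lk}g_l$, with $\deg g_l<k$. Then $\|g_l\|_R\leq e^{l+1}\|g_+\|_{r_*}$. By (\ref{stable}), applied to the $Sg_l$:
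$$\Big(\int_{\re\zeta<-l_0}|\tau|^2d\nu\Big)^{1/2}\leq C\sum_le^{-2l}\|g_l\|_R\leq C\|a\|_{r_*}.$$

We now bound the three terms of (\ref{first}). By these estimates and lemma \ref{restrict}, the first one contributes at most $\Gamma/2+C\sqrt\Gamma\,\|a\|_{r_*}$. By lemma \ref{gain}(1), the second one contributes at most $C\sqrt{k^2+E}\,\|a\|_{r_*}$. The third one contributes at most $2N^3[\tau]\leq CN^3e^{-N/2}\|a\|_{r_*}$.

It follows that $\Gamma\leq C\|a\|^2_{r_*}$. Proposition \ref{speed}, with $\delta=1/(2C)$, then gives $\Gamma\leq\Gamma/2+C'k^2$, with $C'$ independent of $\gamma$. This is false if $\gamma>2C'$. $\square$

\section{\bf Proof of the Runge property.}

{\bf Proof (of \ref{ext}):} We have obtained an admissible pair $(f,m)$, with $f$ defined on $\D_{R_1}$. Let $g$ be as in lemma \ref{close}. The disc $f$ is close to $f_0$ on $\D_{\rho_1}$, except at the points where $F$ is very small. We remove these bubbles by gluing $g$ to the outer part of $f$.

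By lemmas \ref{close} and \ref{minmod}, $|J(F)|\geq e^{-CN^2}\prod|z-a_i|$ on $\D_{\rho_1}$, with at most $CN^2$ factors. By Chebyshev's theorem, the monic real polynomial $\prod(t-|a_i|)$ has modulus at least $e^{-CN^2}$ at some point of any fixed interval. Its derivative is at most $e^{CN^2}$ on $[0,1]$. There is thus an annulus $A=\{t<|z|<t'\}$, with $(\rho+\rho_1)/2<t<t'<\rho_1$ and $t'-t\geq e^{-CN^2}$, on which $|J(F)|\geq e^{-CN^2}$.

Put $F^-=L(F)g$ on $|z|<t'$, and $F^+=F$ on $t<|z|<R_1$. These are bounded maps to $\hX$, and $\delta:=\sup_A|F^+-F^-|\leq e^{-cM}$. On $A$, put $h=(F^+-F^-)/J(F^-)$. By Taylor's formula, $|dP_\alpha(F^-)(F^+-F^-)|\leq C\delta^2$. So (\ref{cramer}) gives:
$$\Big|F^+-F^--\sum_ih_i\,\xi_i(F^-)\Big|\leq e^{CN^2}\delta^2.$$
The Laurent decomposition of $h/Z$ gives $h=h^--h^+$, where $h^\pm$ is holomorphic on the domain of $F^\pm$, $|h^\pm|\leq e^{CN^2}\delta$, and $h^-$ is divisible by $Z$. Move $F^\pm$ by the time-one flow of $\sum h_i^\pm\xi_i$. The new maps take their values in $\hX$, and differ on $A$ by at most $e^{CN^2}\delta^2$.

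We iterate this operation. The total displacement is at most $e^{CN^2-cM}$, so that the lower bound for $J(F^-)$ on $A$ persists, and the iteration converges. The two limits glue to a map $\D_{R_1}\to\hX$. By homogeneity of the $\xi_i$, it is of the form $L(F)g'$ on $|z|<t'$, with $g'-g=o(1)$ and $g'\equiv g\bmod Z$. It thus defines a holomorphic map $\D_{R_1}\to X$, which is $\equiv f_0\bmod Z$, and at distance $o(1)$ from $f_0$ on $\overline\D_\rho$. $\square$

\

{\bf Proof (of \ref{main}):} The Runge property holds for $\C$, by the theorems of Runge and Weierstrass. It is stable under products. It descends under unramified coverings, since $K\cup\Sigma$ has arbitrarily small neighbourhoods with simply connected components. By the Beauville-Bogomolov theorem \cite{Be}, the universal cover of $X$ is the product of some $\C^q$ and of irreducible projective manifolds. We may thus assume that $X$ is irreducible.

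1. Let $f_0,\rho,Z$ be as in theorem \ref{ext}, and fix $1<t<R_1$. Since $R_1$ does not depend on the map, we can apply this theorem repeatedly, after rescaling. We get maps $f_i\equiv f_0\bmod Z$, holomorphic near $\overline\D_{t^i}$, with $f_{i+1}$ as close as we wish to $f_i$ on $\overline\D_{\rho t^i}$. They converge to an entire curve $\equiv f_0\bmod Z$, as close as we wish to $f_0$ on $\overline\D_\rho$.

2. Let now $f,K,\Sigma$ be arbitrary, with $\Sigma$ finite. Enlarge $K\cup\Sigma$ to a finite union of disjoint closed Jordan domains, and join these by arcs, so as to get a contractible compact set $K'$. Extend $f$ continuously to $K'$, and lift it to a continuous map $F:K'\to\hX-\{0\}$, holomorphic in the interior.

By Mergelyan's theorem, the components of $F$ lie in the closure of the polynomials, an algebra with spectrum $K'$. There is thus a form $L$, as in \S 4, such that $L(F)$ has no zero on $K'$. Let $p$ be a polynomial map close to $F$, with the same jets on $\Sigma$. Replacing $F$ by $\varrho(z,p(z))$, we may assume that $f$ is holomorphic on a bounded simply connected domain $V\supset K'$.

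Choose a conformal map $\phi:V\to\D_{R'}$, with $R'>1$, such that $0\notin\phi(\Sigma)$ and $\phi(K')\subset\D_\rho$ for some $\rho<1$. By 1, we approximate $f\circ\phi^{-1}$ by an entire curve, with the same jets on $\phi(\Sigma)$. We compose this curve with a polynomial close to $\phi$ on $K'$, having the same jets on $\Sigma$.

3. If $\Sigma$ is infinite, exhaust $\C$ by closed discs $K_i\supset K$. Apply 2 first to $K$ and $\Sigma\cap K_1$. Apply it then successively to $K_i$ and $\Sigma\cap K_{i+1}$, using the preceding entire curve near $K_i$, and $f$ near the new points. With summable errors, these curves converge to the required one. $\square$

\section{\bf Two applications.}

\begin{corollary} A connected projective manifold with $-K_X$ nef contains a dense entire curve.
\end{corollary}

{\bf Proof:} By \cite{CH}, the universal cover of $X$ is $Y\times W$, where $W$ is rationally connected, and $Y$ is the product of some $\C^q$ and of a projective manifold with $c_1=0$. By \cite{CW}, there is a dense entire curve $h:\C\to W$. By theorem \ref{main}, $Y\times\C$ has the Runge property, and so contains a dense entire curve. Its image under $\mathrm{id}\times h$ is dense in $Y\times W$. $\square$

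\begin{corollary} Let $X$ be a projective manifold with $K_X$ semi-ample, which is not of general type. Then every general fibre of its Iitaka fibration is the closure of an entire curve. In particular, the union of the nonconstant entire curves contains a nonempty Zariski open subset of $X$.
\end{corollary}

{\bf Proof:} These fibres are smooth, connected, of positive dimension, and their canonical bundle is torsion. $\square$

\begin{remark} Conjecture \ref{conj} is not proved here for arbitrary special manifolds. In view of the decomposition of \cite{Ca10}, the natural next step is a version of theorem \ref{ext} for singular orbifold pairs with $c_1=0$, and for families of these. The Oka-1 property of \cite{AF}, conjectured for special manifolds in \cite[Conjecture 10.1]{A1}, also concerns maps from all open Riemann surfaces, while we have treated maps from $\C$.
\end{remark}

\end{document}
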